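# The Ellis group of an NIP group does not depend on the model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chernikov and Simon proved that the Ellis group of a definably amenable NIP group is $G/G^{00}$, and hence does not depend on the model over which it is computed. For general NIP groups the identification with $G/G^{00}$ fails, and model independence has remained open. We prove model independence, up to isomorphism of topological groups, for all NIP groups. We also prove it for all definable actions in NIP theories, and for NIP formulas in arbitrary theories. Finally, we show that for an NIP group all subflows of $S_G(M)$, over all models $M$, have the same Ellis group.

## 1. Introduction

Let $T$ be a complete theory, $G$ a $\emptyset$-definable group and $M\models T$. The Stone space $S_G^{\rm ext}(M)$ of the algebra of externally definable subsets of $G(M)$ is a compact semigroup. If $I$ is a minimal left ideal and $u\in I$ is idempotent, then $K(M)=uI$ is a group, the *Ellis group* of $G$ over $M$. It carries Ellis's $\tau$-topology, and up to isomorphism it does not depend on $I$ or $u$. The Ellis group of any flow is defined in the same way from its enveloping semigroup.

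Newelski [Ne] introduced $K(M)$ as a substitute for the group of generic types of a stable group, and found a canonical epimorphism $K(M)\to G/G^{00}_M$. A basic question in the subject is whether this construction gives a model-theoretic invariant at all.

> **Question** (see [BZ, Question 11.10] and [St]). If $T$ is NIP, is $K(M)$ independent of $M$?

### Previous results

Chernikov and Simon [CS] proved that $K(M)\cong G/G^{00}$ when $G$ is NIP and definably amenable. Hoffmann and Krupiński [HK2] extended this theorem to tame hereditarily amenable flows. Without amenability the identification fails: $\mathrm{SL}_2(\mathbb R)$ has Ellis group $\mathbb Z/2\mathbb Z$, although $G=G^{00}$ [GPP].

For non-amenable groups, model independence was known in classes where the Ellis group can be computed from a structure theory. See Jagiella [Ja] for the o-minimal setting, and Yao and Zhang [YZ] for all groups definable over $\mathbb Q_p$ or over an o-minimal expansion of $\mathbb R$.

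For general NIP groups, $K(M)$ is a compact Hausdorff group, by Chernikov, Gannon and Krupiński [CGK] in the countable case and Basso and Zucker [BZ] in general. Stonestrom [St] proved that $|K(M)|\le 2^{|T|}$. In arbitrary theories, Malinowski and Newelski [MN] embedded $K(M)$ in $K(N)$ for suitable $M\prec N$, assuming that every minimal left ideal over $N$ is a group. For a different flow, that of the automorphism group of a monster model, absoluteness of the Ellis group was proved in [KNS].

### New results

**Theorem A.** *Let $T$ be NIP and $M_1,M_2\models T$. Then $K(M_1)\cong K(M_2)$ as topological groups, by an isomorphism commuting with the canonical maps to $G/G^{00}$.*

The proof is local. Call a nonempty set $\Delta$ of NIP formulas $\varphi(x;y)$, with $x$ ranging over $G$, *admissible* if it is closed under Boolean combinations (with parameter variables renamed apart) and under
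$$\varphi(x;y)\mapsto\varphi^\circ(x;y,z_1,z_2):=\varphi(z_1xz_2;y).$$
Let $K_\Delta(M)$ be the Ellis group obtained from the subsets of $G(M)$ that are externally defined by formulas in $\Delta$.

**Theorem A′.** *For arbitrary $T$ and admissible $\Delta$, the topological group $K_\Delta(M)$ is independent of $M$.*

The next two theorems concern ordinary type spaces.

**Theorem B.** *Let $T$ be NIP, and let $G$ act $\emptyset$-definably on a $\emptyset$-definable set $Z$. Then the Ellis group of the flow $(G(M),S_Z(M))$ is independent of $M$, as a topological group.*

**Theorem C.** *Let $T$ be NIP. For every $M$ and every $q\in S_G(M)$, the map $k\mapsto kq$ is injective on $K(M)$. Consequently all nonempty subflows of $S_G(M)$, over all models $M$, have the same Ellis group, namely the group of Theorem A.*

NIP cannot be dropped. For an infinite $\mathbb F_2$-vector space with a nondegenerate alternating form, the quotient $G/G^{00}_M$ of $K(M)$ is already unbounded in size.

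### The idea

We compare $M$ with a nonstandard extension $M^*$. There are two obstacles. Minimality does not transfer: in the circle group the type $0^+$ is almost periodic over $\mathbb R$, but its heir over a saturated model is not. Also, $M^*$ has externally definable sets that are not internal.

We therefore transfer the Haar measure $h$ of the Ellis group. Its orbit closure is proximal, and finite VC-dimension implies that a fixed finite subset of $G(M)$ witnesses this, to a given accuracy, for all instances of a formula (Proposition 3.4). That statement is universal, so it passes to $M^*$. An argument in the style of the $(p,q)$-theorem extends it to the non-internal sets (Proposition 4.1). This forces the transferred measure, multiplied by a minimal idempotent, to be the Haar measure of $K(M^*)$.

## 2. Three lemmas on VC families

We identify a set with its indicator function, and an ultrafilter with a $\{0,1\}$-valued measure. A *VC family* is a family of sets of finite VC-dimension. We use the following standard facts (see [Si, Chapter 6]).

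- If $X\subseteq2^\Omega$ has VC-dimension at most $\delta$, then so does its closure, and the dual family has VC-dimension less than $2^{\delta+1}$.
- **VC theorem.** For all $\delta$ and $\varepsilon>0$ there is $m=m(\delta,\varepsilon)$ with the following property. For any family of VC-dimension at most $\delta$ on a finite probability space, there is an $m$-tuple of points whose empirical measure is within $\varepsilon$ of the given measure on every set of the family.

**Lemma 2.1.** *Let $\mathcal A$ be a VC family of clopen subsets of a nonempty space, and let $r\ge1$. There is a finite collection $\mathcal O$ of nonempty clopen sets such that, for any $A_1,\dots,A_r\in\mathcal A$, there is $U\in\mathcal O$ on which every $A_i$ is constant.*

*Proof.* For $r=1$, take the atoms generated by a Boolean independent subfamily of $\mathcal A$ of largest size. This size is finite because the dual family is VC. For larger $r$, apply the case $r=1$ inside each set obtained for $r-1$. ∎

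**Lemma 2.2.** *Let $\lambda$ be a Radon probability measure on a compact Hausdorff space. Let $(A_i)$ be members of a VC family of clopen sets, and let $A=\lim_{\mathcal D}A_i$ be their pointwise limit along an ultrafilter $\mathcal D$. Then $A$ is measurable for the completion of $\lambda$, and $\lambda(A)=\lim_{\mathcal D}\lambda(A_i)$.*

*Proof.* Call a compact set *good* if it has positive measure and there is $e\in\{0,1\}$ such that $A_i$ is identically $e$ on it for $\mathcal D$-almost all $i$.

Every Borel set of positive measure contains a nonempty compact set all of whose nonempty relatively open subsets have positive measure. By Lemma 2.1, that compact set has a good subset. So a maximal disjoint family of good sets is countable and has conull union.

Thus for each $\varepsilon>0$ there is a finite union of good sets of measure greater than $1-\varepsilon$. On this union, $A=A_i$ for almost all $i$. Both conclusions follow. ∎

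The next lemma uses the linear programming argument behind the $(p,q)$-theorem [AK, Ma].

**Lemma 2.3.** *For all $\delta,n$ there is $m$ with the following property. Let $X\subseteq2^\Omega$ be closed and of VC-dimension at most $\delta$. Let $D\subseteq\Omega$ and $\sigma:D\to\{0,1\}$. Suppose that every restriction of $\sigma$ to at most $m$ points extends to a member of $X$. Then for any ultrafilters $p_1,\dots,p_n$ on $\Omega$ containing $D$, there is $B\in X$ such that*
$$\{a\in D:B(a)=\sigma(a)\}\in p_i\qquad\text{for all }i.$$

*Proof.* Put $\varepsilon=1/(3n)$, $m=m(\delta,\varepsilon)$ and $s=m(2^{\delta+1},\varepsilon)$. The error sets $E_B=\{a\in D:B(a)\ne\sigma(a)\}$, for $B\in X$, form a family of VC-dimension at most $\delta$.

Let $D_0\subseteq D$ be finite and nonempty. For any probability measure $\lambda$ on $D_0$, take an $m$-tuple from the VC theorem, and take $B$ agreeing with $\sigma$ on it. Then $\lambda(E_B)\le\varepsilon$. By the minimax theorem, there is a finitely supported distribution of $B\in X$ under which each $a\in D_0$ lies in $E_B$ with probability at most $\varepsilon$. The VC theorem for the dual family now gives $B_1,\dots,B_s\in X$ such that each $a\in D_0$ lies in $E_{B_t}$ for at most $2\varepsilon s$ indices $t$.

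By compactness of $X^s$, a single tuple has this property for all $a\in D$. Each $p_i$ then contains $E_{B_t}$ for at most $2\varepsilon s$ indices $t$. Since $2\varepsilon sn<s$, some $E_{B_t}$ belongs to no $p_i$. ∎

## 3. VC systems and their Ellis groups

### 3.1. Setting

A *VC system* on a group $\Gamma$ is a nonempty collection $\mathfrak X$ of nonempty closed VC families $X\subseteq2^\Gamma$ such that:

- each $X\in\mathfrak X$ is invariant under left and right translations;
- for $X_1,X_2\in\mathfrak X$, some $X\in\mathfrak X$ contains all Boolean combinations of a member of $X_1$ and a member of $X_2$.

In the main example $\Gamma=G(M)$. Let $X_\varphi(M)$ be the closure in $2^\Gamma$ of $\{\varphi(G(M);b):b\in M\}$. This is exactly the family of sets externally defined by $\varphi$. For admissible $\Delta$, the finite unions of the families $X_{\varphi^\circ}(M)$, $\varphi\in\Delta$, form a VC system $\mathfrak X_\Delta(M)$.

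Fix a VC system. Let $S$ be the Stone space of the Boolean algebra $\mathcal B=\bigcup\mathfrak X$. We regard elements of $\Gamma$ as points of $S$, and members of $\mathcal B$ as clopen subsets of $S$. The latter does not change VC-dimensions. For $p,q\in S$ and $A\in\mathcal B$, put
$$d_qA=\{g\in\Gamma:g^{-1}A\in q\}=\lim_{a\to q}Aa^{-1},\qquad (pq)(A)=p(d_qA).$$
Since each $X\in\mathfrak X$ is closed and right invariant, $d_qX\subseteq X$. Also $d_{pq}=d_pd_q$. So $S$ is a semigroup, the maps $p\mapsto pq$ are continuous, and $S$ is its own enveloping semigroup.

We say that $S$ *acts on* a $\Gamma$-flow $Y$ if the action of $\Gamma$ extends to a semigroup action of $S$ with each map $s\mapsto sy$ continuous. We use the following classical facts ([Gl], [Rz, Appendix A]; see also [HK2, §2]).

**(E1)** The minimal left ideals of $S$ are its minimal subflows. Each minimal left ideal $I$ contains an idempotent $u$. Then $pu=p$ for $p\in I$, and $K=uI=uSu$ is a group. If $S$ acts on $Y$ and $y\in Y$, then $Iy$ is a minimal subflow, and $y$ is almost periodic if and only if $y\in Iy$.

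**(E2)** The $\tau$-closure of $H\subseteq K$ consists of those elements of $K$ that are limits of nets $g_ik_i$, with $k_i\in H$, $g_i\in\Gamma$ and $g_i\to u$. This topology is compact and $T_1$, and multiplication is separately continuous. If a net in $K$ converges to $p$ in $S$, then it $\tau$-converges to $up$. Different choices of $(I,u)$ give groups that are topologically isomorphic through multiplications by idempotents.

**(E3)** If $S$ acts on $Y$, then the Ellis group of $Y$ is the quotient of $K$ by $\{k:ky=uy\text{ for all }y\in Y\}$, with the quotient topology.

Fix $I$, $u$ and $K$.

**Lemma 3.1.** *Suppose that $S$ acts on $Y$ and that $y,y'\in uY$ are distinct. Then $sy\ne sy'$ for all $s\in S$. If $Y$ is a Stone space, there are finitely many clopen sets such that, for every $s\in S$, one of them separates $sy$ from $sy'$.*

*Proof.* We have $(usu)^{-1}sy=y$, and likewise for $y'$. The second assertion follows by compactness of $S$. ∎

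In particular, every $k\in K\setminus\{u\}$ has *witnesses*: sets $A_1,\dots,A_r\in\mathcal B$ such that, for every $p\in I$, some $A_i$ separates $p$ from $pk$.

Hausdorffness in the next lemma is due to [CGK, BZ]. For VC systems it has a short proof, which we include.

**Lemma 3.2.**

(a) *For clopen $U,V\subseteq I$, the set $\{k\in K:Uk\cap V\ne\emptyset\}$ is $\tau$-open.*

(b) *$K$ is a compact Hausdorff topological group. If $\overline K$ is its closure in $S$, then the map $\overline K\to(K,\tau)$, $p\mapsto up$, is continuous.*

*Proof.* (a) Suppose that $k=\lim g_ik_i\in K$, where $g_i\to u$ and $Uk_i\cap V=\emptyset$. If $g\in\Gamma$ and $gu\in U$, then eventually $gg_iu\in U$, and hence $gg_ik_i\notin V$. So $(gu)k\notin V$. Since $\Gamma u\cap U$ is dense in $U$, we get $Uk\cap V=\emptyset$.

(b) Let $k\ne u$ have witnesses $A_1,\dots,A_r\in X$. They partition $I$ into finitely many clopen sets $V$ with $V\cap Vk=\emptyset$. Take $\mathcal O$ from Lemma 2.1 for $X$ and $r$, in the space $I$. For every $l\in K$, the sets $d_lA_i$ are all constant on some $U\in\mathcal O$. Hence $K$ is the finite union of the sets
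$$C_{U,V}=\{l\in K:Ul\subseteq V\}.$$
These are closed by (a), so one of them has nonempty interior $O$. Since $O\cap Ok=\emptyset$, left translates of $O$ and $Ok$ separate $u$ from $k$. So $K$ is Hausdorff, and it is a topological group by Ellis's joint continuity theorem.

The last assertion follows from (E2) and the theorem on extension by continuity from a dense subset into a regular space. ∎

### 3.2. Measures

Let $P$ be the space of finitely additive probability measures on $\mathcal B$, or equivalently Radon probability measures on $S$. It is compact in the topology of pointwise convergence. It is also complete for the seminorms
$$\|\mu-\nu\|_X=\sup_{A\in X}|\mu(A)-\nu(A)|\qquad(X\in\mathfrak X).$$
For $Q\subseteq S$, let $\operatorname{Av}(Q)$ be the closure, for these seminorms, of the set of finite averages of elements of $Q$.

If $\mu$ is concentrated on a closed set $Q$, then $\mu\in\operatorname{Av}(Q)$, as in [HP]. Indeed, fix $X$ and $\varepsilon$. For each finite $X_0\subseteq X$, the VC theorem gives a tuple in $Q^m$ whose average is within $\varepsilon$ of $\mu$ on $X_0$, with $m$ independent of $X_0$. Now use compactness of $Q^m$.

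Extend multiplication bilinearly to finite averages. For $p,q\in S$ we have
$$(\mu q)(A)=\mu(d_qA),\qquad (p\mu)(A)=\lim_{g\to p}\mu(g^{-1}A),\tag{1}$$
and therefore
$$\|\lambda\mu-\lambda'\mu'\|_X\le\|\lambda-\lambda'\|_X+\|\mu-\mu'\|_X.\tag{2}$$
So multiplication extends to an associative operation on $P=\operatorname{Av}(S)$ that is affine in each variable and satisfies (1) and (2). Each function $p\mapsto(p\mu)(A)$ on $S$ is a uniform limit of continuous functions. Thus $S$ acts on the flow $P$.

Let $\mathfrak h$ be the completed Haar probability measure on $K$. The measure in part (a) below appears in [CGK] and [HK1].

**Proposition 3.3.**

(a) *The formula $h(A)=\mathfrak h(A\cap K)$ defines a measure $h\in\operatorname{Av}(K)$. For all $\mu\in\operatorname{Av}(K)$ we have $\mu h=h\mu=h$.*

(b) *The functions $\rho_X(k)=\sup_{A\in X}h(A\triangle d_kA)$ are continuous on $K$. If $k$ has $r$ witnesses in $X$, then $\rho_X(k)\ge1/r$. A net $(k_i)$ converges to $u$ in $K$ if and only if $\rho_X(k_i)\to0$ for all $X\in\mathfrak X$.*

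(c) *If $H\subseteq K$ and $h\in\operatorname{Av}(H)$, then $H$ is $\tau$-dense in $K$.*

*Proof.* (a) Lift $\mathfrak h$ to a Radon probability measure $\lambda$ on $\overline K$ along the continuous surjection $p\mapsto up$. For $k\in K$, Lemma 2.2 applied to the sets $g^{-1}A$, as $g\to k$, gives
$$(k\lambda)(A)=\lambda\{p\in\overline K:A\in kp\}.$$
The measurable set on the right is the preimage of $k^{-1}(A\cap K)$. Approximate it and its complement from inside by compact sets, and take their images in $K$. This shows that $k^{-1}(A\cap K)$ is $\mathfrak h$-measurable, with the same measure.

Hence $h$ is well defined and $k\lambda=h$ for every $k\in K$. Since $\lambda\in\operatorname{Av}(\overline K)$, (2) gives $h=u\lambda\in\operatorname{Av}(K)$. Also $kh=k\lambda=h$, and $hk=h$ by right invariance of $\mathfrak h$. These identities extend to $\operatorname{Av}(K)$ by (2).

(b) Approximate $h$ within $\varepsilon$, on all symmetric differences of members of $X$, by an average of finitely many points. Members of $X$ that agree at these points are $\varepsilon$-close in measure. So $\{A\cap K:A\in X\}$ is totally bounded in $L^1(K)$. Now $(d_kA)\cap K=(A\cap K)k^{-1}$, and right translation is a continuous isometric action on $L^1(K)$. Hence $\rho_X$ is continuous.

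If $A_1,\dots,A_r$ are witnesses for $k$, then the sets $A_i\triangle d_kA_i$ cover $K$. This gives the lower bound. So $u$ is the only common zero of the functions $\rho_X$, and the last assertion follows by compactness.

(c) Suppose that $l\in K$ is not in the $\tau$-closure of $H$. By (E2) there are $V\in u$ and $A\in l$ such that $(gk)(A)=0$ for all $g\in V$ and $k\in H$. Replacing $A$ by $A\cap d_{l^{-1}}V$, which still belongs to $l$, we may assume $A\subseteq d_{l^{-1}}V$. Since $h\in\operatorname{Av}(H)$, we have $(gh)(A)=0$ for $g\in V$. By continuity, $(ph)(A)=0$ whenever $V\in p$.

Now let $g\in\Gamma$ be arbitrary. If $(gk)(A)=0$ for all $k\in K$, then $(gh)(A)=0$. Otherwise $A\in gk$ for some $k\in K$. Then $V\in gkl^{-1}$, so again $(gh)(A)=(gkl^{-1}h)(A)=0$.

Thus all left translates of $A$ are $h$-null. But $A$ meets $I$, so finitely many of these translates cover $I$. This is a contradiction. ∎

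### 3.3. Uniform proximality

The point of the next proposition is that $F$ does not depend on the sets $A_i$.

**Proposition 3.4.** *Given $X\in\mathfrak X$, $r\ge1$ and $\varepsilon>0$, there is a finite $F\subseteq\Gamma$ such that, for all $A_1,\dots,A_r\in X$ and $p,q\in S$:*

(a) *there are $f,f'\in F$ with $(fpu)(A_i)=(f'qu)(A_i)$ for all $i$;*

(b) *there is $f\in F$ with $|(fph)(A_i)-(fqh)(A_i)|\le\varepsilon$ for all $i$.*

*Proof.* Choose an average $\nu$ of elements $k_1,\dots,k_n\in K$ with $\|h-\nu\|_X\le\varepsilon/2$. Take $\mathcal O$ from Lemma 2.1 for $(n+1)r$ members of $X$, in the space $I$. Given $A_1,\dots,A_r$, there is $U\in\mathcal O$ on which all $A_i$ and all $d_{k_t}A_i$ are constant. On $U$, the function $s\mapsto(s\nu)(A_i)$ is constant, so $s\mapsto(sh)(A_i)$ has oscillation at most $\varepsilon$.

Put $Y=Sh=Ih$, a minimal flow. Since $\mathcal O$ is finite, it suffices to find, for each $U\in\mathcal O$, a finite subset of $\Gamma$ with two properties:

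- every point of $I$ is moved into $U$ by one of its elements;
- every pair of points of $Y$ is moved into $Uh$ by one of its elements.

The first property follows from minimality of $I$. It also shows that finitely many translates of the closed set $Uh$ cover $Y$. So $Uh$ has nonempty interior $O$ in $Y$.

For every $y=sh\in Y$ we have $uy=(usu)h=h$. Choose $g\in\Gamma$ with $gh\in O$. Then $gu$ maps all of $Y$ into $O$. Approximating $gu$ by elements of $\Gamma$, we see that any two points of $Y$ are moved into $O$ by a common element of $\Gamma$. Compactness of $Y^2$ gives the second property. ∎

## 4. The transfer theorem

Let $\mathfrak V=(V_\xi,\in)$, with constants for all its elements. Here $\xi$ is a limit ordinal large enough that $V_\xi$ contains all the objects under discussion. Fix an elementary extension $\mathfrak V^*$. We use the usual notation and terminology of nonstandard analysis. In particular $S^*$ is a semigroup containing $S$ and the image of $\Gamma^*$.

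For $X\in\mathfrak X$, the family $X^*$ consists of internal subsets of $\Gamma^*$. Let $X'$ be its ordinary, external closure in $2^{\Gamma^*}$. Then $\mathfrak X'=\{X':X\in\mathfrak X\}$ is a VC system on $\Gamma^*$, because translations and Boolean operations are continuous. We denote its associated objects by $\mathcal B'$, $S'$ and $P'$.

**Proposition 4.1.** *There is a semigroup homomorphism $j:S^*\to S'$, with $j(g)=g$ for $g\in\Gamma^*$, such that the following hold for every $X\in\mathfrak X$.*

(a) *$j(p)(B)=p(B)$ for all $p\in S^*$ and $B\in X^*$.*

(b) *Let $W\subseteq X^*$ be internal and internally closed, for example $W=X^*$. Let $A$ belong to the external closure of $W$. For any finitely many $p_1,\dots,p_n\in S^*$, there is $B\in W$ with $j(p_i)(A)=p_i(B)$ for all $i$.*

*Proof.* We first work with elements $\mathfrak p\in(\beta\Gamma)^*$. These are ultrafilters on the algebra of all internal subsets of $\Gamma^*$.

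*Claim. Every $A\in X'$ is constant on some member of $\mathfrak p$.*

This is analogous to the uniqueness of coheirs of definable types [CPS]. Let $t$ be a standard integer exceeding the VC-dimension of $X$. Write $\forall^{\mathfrak p}a$ for "for all $a$ in some member of $\mathfrak p$". On every $t$-tuple some pattern is omitted by $X$, and a tensor power of an ultrafilter is an ultrafilter. So by transfer there is $\eta\in\{0,1\}^t$ such that
$$\forall^{\mathfrak p}a_1\cdots\forall^{\mathfrak p}a_t\ \ \neg\exists B\in X^*\ \bigwedge_{i\le t}B(a_i)=\eta_i.$$
Suppose that $A$ is nonconstant on every member of $\mathfrak p$. Then we can choose $a_1,\dots,a_t$ successively in the sets given by these quantifiers, with $A(a_i)=\eta_i$. But $A$ agrees with a member of $X^*$ on this finite tuple. This contradiction proves the claim.

By the claim,
$$j(\mathfrak p)=\{A\in\mathcal B':A\text{ contains a member of }\mathfrak p\}$$
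is an ultrafilter on $\mathcal B'$. It agrees with $\mathfrak p$ on each $X^*$, and $j(g)=g$.

We next prove (b) for $\mathfrak p_1,\dots,\mathfrak p_n\in(\beta\Gamma)^*$. Choose $D_i\in\mathfrak p_i$ on which $A$ is constant, and put $D=\bigcup_iD_i$. The restriction $\sigma$ of $A$ to $D$ is internal, since it is the indicator function of a union of some of the $D_i$. Every finite restriction of $\sigma$ extends to a member of $W$. The number $m$ in Lemma 2.3 is standard, so the transfer of that lemma applies. It gives $B\in W$ with $\mathfrak p_i(B)=j(\mathfrak p_i)(A)$ for all $i$.

The restriction map $(\beta\Gamma)^*\to S^*$ is a surjective homomorphism. Applying the previous paragraph to two lifts of the same $p\in S^*$ shows that $j$ factors through $S^*$. This gives (a) and (b).

Finally, let $A\in j(\mathfrak p\mathfrak q)$, say $A\supseteq D\in\mathfrak p\mathfrak q$. The internal set $\{g:g^{-1}D\in\mathfrak q\}$ belongs to $\mathfrak p$ and is contained in $d_{j(\mathfrak q)}A$. So $A\in j(\mathfrak p)j(\mathfrak q)$, and $j$ is a homomorphism. ∎

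Extend $j$ linearly to finite averages of elements of $S$. By (b) and transfer,
$$\|j(\mu)-j(\nu)\|_{X'}\le\|\mu-\nu\|_X.\tag{3}$$
So $j$ extends to a map $P\to P'$ satisfying (3).

**Theorem 4.2.** *Let $I'$ be a minimal left ideal contained in $S'j(u)$, let $v\in I'$ be idempotent, and put $K'=vI'$. Then*
$$\theta:K\to K',\qquad\theta(k)=v\,j(k),$$
*is an isomorphism of topological groups.*

*Proof.* **Step 1: uniform proximality transfers.** Let $X,r,\varepsilon,F$ be as in Proposition 3.4. We claim that for all $A_1,\dots,A_r\in X'$ and $p,q\in S'$:

(a′) there are $f,f'\in F$ with $(fp\,j(u))(A_i)=(f'q\,j(u))(A_i)$ for all $i$;

(b′) there is $f\in F$ with $|(fp\,j(h))(A_i)-(fq\,j(h))(A_i)|\le5\varepsilon$ for all $i$.

Since $F$ is finite, both conditions are closed in $(p,q)$. So we may assume $p,q\in\Gamma^*$.

Choose an average $\nu$ of elements $k_1,\dots,k_n\in K$ with $\|h-\nu\|_X\le\varepsilon$. Consider the finitely many elements $fpu$, $fqu$, $fpk_t$, $fqk_t$ of $S^*$, for $f\in F$ and $t\le n$. By Proposition 4.1(b), there are $B_i\in X^*$ with $j(s)(A_i)=s(B_i)$ for each such element $s$.

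The transfer of Proposition 3.4(a), applied to the sets $B_i$, gives (a′). Proposition 3.4(b) holds with $\nu$ and $3\varepsilon$ in place of $h$ and $\varepsilon$. Its transfer gives (b′) with $j(\nu)$ and $3\varepsilon$. Then (2) and (3) give (b′) as stated.

**Step 2: $\theta$ is a homomorphism into $K'$.** By (a′), no clopen set separates two subflows of $S'j(u)$. So $I'$ is the only minimal subflow of $S'j(u)$.

For $k\in K$, the minimal subflow $I'j(k)$ is contained in $S'j(u)$, since $j(k)=j(k)j(u)$. It therefore equals $I'$. Thus $vj(k)\in K'$ and $vj(k)v=vj(k)$, so
$$\theta(k)\theta(l)=vj(k)j(l)=\theta(kl).$$

**Step 3: $\theta$ is injective.** Let $k\ne u$ have witnesses $A_1,\dots,A_r$. By transfer and Proposition 4.1(a), for every $g\in\Gamma^*$ some $A_i^*$ separates $gj(k)$ from $gj(u)$. By continuity, some $A_i^*$ separates $vj(k)$ from $vj(u)$.

**Step 4: Haar measure transfers.** Let $h'\in P'$ be the measure given by Proposition 3.3 for $K'$. We show that
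$$h'=v\,j(h).\tag{4}$$
Let $l\in K'$. Apply (b′) with $p=l$ and $q=v$, for all finite collections of sets in $\mathcal B'$ and all $\varepsilon>0$. By compactness there is $s\in S'$ with $sl\,j(h)=sv\,j(h)$. Both $l\,j(h)$ and $v\,j(h)$ lie in $vP'$, so they are equal by Lemma 3.1.

Thus $\mu=v\,j(h)$ satisfies $l\mu=\mu$ for all $l\in K'$. Since $h'\in\operatorname{Av}(K')$, it follows that $h'\mu=\mu$.

On the other hand, (2) and (3) give $\mu\in\operatorname{Av}(\theta(K))\subseteq\operatorname{Av}(K')$. So $h'\mu=h'$ by Proposition 3.3(a). This proves (4).

In particular $h'\in\operatorname{Av}(\theta(K))$. By Proposition 3.3(c), $\theta(K)$ is dense in $K'$.

**Step 5: $\theta$ is continuous.** By Proposition 3.3(b), it suffices to prove that $\rho_{X'}(\theta(k))\le\rho_X(k)$ for all $X\in\mathfrak X$ and $k\in K$.

Let $X_1\in\mathfrak X$ contain all symmetric differences of members of $X$. Choose an average $\nu$ of elements $k_1,\dots,k_n\in K$ with $\|h-\nu\|_{X_1}\le\varepsilon$. By (2), (3) and (4), we have $\|h'-vj(\nu)\|_{X_1'}\le\varepsilon$.

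Let $A\in X'$. Choose $g\in\Gamma^*$ so close to $v$ that $\theta(l)(A)=j(l)(g^{-1}A)$ for all $l\in\{k_t,k_tk:t\le n\}$. By Proposition 4.1(b) and transfer, there is $B\in X$ with $\theta(l)(A)=l(B)$ for all these $l$. Hence
$$
\begin{aligned}
h'(A\triangle d_{\theta(k)}A)
&\le\varepsilon+\frac1n\sum_{t\le n}\bigl|\theta(k_t)(A)-\theta(k_tk)(A)\bigr|\\
&=\varepsilon+\nu(B\triangle d_kB)\ \le\ 2\varepsilon+\rho_X(k).
\end{aligned}
$$
Since $A$ and $\varepsilon$ were arbitrary, the required inequality follows.

So $\theta$ is a continuous injective homomorphism of compact Hausdorff groups with dense image. It is therefore an isomorphism. ∎

### Proof of Theorems A and A′

Let $M^*$ be the nonstandard extension of $M$, viewed as a model of $T$. We have $X_\varphi(M)'=X_\varphi(M^*)$. Indeed, $X_\varphi(M)^*$ contains all instances of $\varphi$ over $M^*$, and by transfer each of its members agrees with such an instance on any finite set. Theorem 4.2 therefore gives $K_\Delta(M)\cong K_\Delta(M^*)$.

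Every ultrapower of $M$ has the form $M^*$. By the Keisler–Shelah theorem, any two models of $T$ have isomorphic ultrapowers. This proves Theorem A′. Taking $\Delta$ to consist of all formulas gives the isomorphism in Theorem A.

It remains to check compatibility with the maps to $G/G^{00}$. These are semigroup homomorphisms, so they send idempotents to the identity. Moreover, the image of a type is determined by its restriction to any submodel. Since $j(k)$ and $k$ give the same type over $M$, the map $\theta$ is compatible. So are the isomorphisms in (E2).

If $M_1\prec M_2$, apply the Keisler–Shelah theorem with constants for $M_1$. The resulting isomorphism of ultrapowers preserves types over $M_1$, so it is compatible too. For arbitrary $M_1,M_2$, pass to a common elementary extension. ∎

## 5. Definable actions: proof of Theorem B

From now on $T$ is NIP and $\Delta$ consists of all formulas. For $q\in S_Z(M)$ and a formula $\psi(z)$ over $M$, the set $d_q\psi=\{g\in G(M):\psi\in gq\}$ is externally definable. The semigroup $S=S_G^{\rm ext}(M)$ acts on $S_Z(M)$ by $(pq)(\psi)=p(d_q\psi)$. For a fixed formula $\psi(z;y)$, all the sets $d_q\psi(z;b)$ lie in a single $X\in\mathfrak X_\Delta(M)$.

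By (E3), the Ellis group of $S_Z(M)$ is $K/H$, where
$$H=\{k\in K:kq=uq\text{ for all }q\in S_Z(M)\}.$$
Define $H'\le K'$ in the same way over $M^*$. By the Keisler–Shelah theorem, it suffices to show that $\theta(H)=H'$.

Each $q\in S_Z(M)$ gives a type $q^*\in S_Z(M^*)$ by transfer. Proposition 4.1(a) gives $j(p)q^*=(pq)^*$ for $p\in S$. We claim that for $k\in K$,
$$kq=uq\iff\theta(k)q^*=vq^*.\tag{5}$$
For the forward direction, transfer and multiply by $v$.

Conversely, suppose that $kq\ne uq$. By Lemma 3.1, finitely many formulas suffice to separate $gkq$ from $guq$ for all $g\in G(M)$. By transfer they separate $g(kq)^*$ from $g(uq)^*$ for all $g\in G(M^*)$. Letting $g\to v$ gives $\theta(k)q^*\ne vq^*$. This proves (5), and hence $\theta^{-1}(H')\subseteq H$.

Now let $k\in H$, let $q'\in S_Z(M^*)$, and let $\psi(z;b)$ be a formula over $M^*$. The internal family
$$W=\{d_q\psi(z;b):q\in S_Z(M)^*\}$$
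is internally closed, because it is internally a continuous image of a compact space. By transfer, $k$ and $u$ agree on $W$. Since $q'$ is a limit of realized types, $d_{q'}\psi(z;b)$ lies in the external closure of $W$. By Proposition 4.1(b), $j(k)$ and $j(u)$ agree on this set.

Hence $j(k)q'=j(u)q'$. Multiplying by $v$ shows that $\theta(k)\in H'$. ∎

## 6. Freeness: proof of Theorem C

Call $q\in S_G(M)$ *free* if $k\mapsto kq$ is injective on $K$. Equivalently, $kq=uq$ only for $k=u$. By (E3) and Theorem A, it suffices to show that all types are free.

Choose $\mathfrak V^*$ so that $N=M^*$ is $\kappa$-saturated and strongly $\kappa$-homogeneous, for a large $\kappa>|M|+|T|$. For example, take a special model whose cardinality has sufficiently large cofinality [Ho, §10.4]. By (5), it suffices to prove freeness over $N$.

So from now on $\Gamma,S,I,u,K$ refer to $N$, and *small* means of size less than $\kappa$. We use the following consequence of the theorem of Chernikov and Kaplan that forking equals dividing over models ([CK]; see [CS, §2.2]).

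**Fact 6.1.** *Every nonempty closed $\operatorname{Aut}(N/M)$-invariant subset of $S_G(N)$ contains an $M$-invariant type.*

**Lemma 6.2.** *Let $q\in S_G(N)$ be a limit of almost periodic types. Then $\overline{\Gamma q}$ has a unique minimal subflow. If $q$ is $M$-invariant, this subflow contains an $M$-invariant type.*

*Proof.* Fix $\psi(x;y)$. Take $X$ containing all the sets $d_{q'}\psi(x;b)$, and take $F$ from Proposition 3.4 with $r=1$. If $q'$ is almost periodic, then $q'=pq'$ for some $p\in I$. Proposition 3.4(a), applied to $gp$ and $g'p$, shows the following:

> For all $b$ and all $g,g'\in\Gamma$, there are $f,f'\in F$ such that $fgq'$ and $f'g'q'$ agree on $\psi(x;b)$.

This is a closed condition on $q'$, so it holds for $q$. By continuity it holds with any two points of $\overline{\Gamma q}$ in place of $gq$ and $g'q$. So no formula separates two subflows of $\overline{\Gamma q}$, which proves uniqueness.

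If $q$ is $M$-invariant, then its unique minimal subflow is $\operatorname{Aut}(N/M)$-invariant, and Fact 6.1 applies. ∎

**Lemma 6.3.** *If a minimal subflow $Y\subseteq S_G(N)$ contains an $M$-invariant type $w$, then every type in $Y$ is free.*

*Proof.* Put $E=\Gamma w$. Every $p\in E$ is invariant over a small set. We first extend each $p\in E$ to $\hat p\in S$, as in the construction of Simon's retraction onto finitely satisfiable types [Si, Chapter 3].

Let $A\in X_\varphi(N)$, and let $n$ exceed the VC-dimension of $\varphi$. For $\eta\in\{0,1\}^n$ put
$$R_\eta(x_1,\dots,x_n):=\exists y\bigwedge_{i\le n}\varphi(x_i;y)^{\eta_i},$$
where $\varphi^1=\varphi$ and $\varphi^0=\neg\varphi$. No tuple satisfies all the $R_\eta$. Every tuple in $\Gamma^n$ on which $A$ has pattern $\eta$ satisfies $R_\eta$.

Let $p\in E$ be invariant over a small set $C_0$. Its Morley sequences of length $n$ over $C_0$ all have the same type, so they all fail some fixed $R_\eta$. It follows that $A$ is constant on the realizations of $p|C$ for some small $C$. Otherwise we could choose such a Morley sequence, term by term, with $A$-pattern $\eta$. Thus
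$$\hat p=\{A\in\mathcal B:A\text{ contains all realizations in }N\text{ of }p|C\text{ for some small }C\}$$
is an element of $S$ extending $p$. Clearly $\widehat{gp}=g\hat p$.

*Claim. Let $A\in\mathcal B$, and let $D$ be a definable set meeting $E$. Then there is a definable $D'\subseteq D$ meeting $E$ such that $p\mapsto\hat p(A)$ is constant on $E\cap D'$.*

Suppose not, and take $\varphi$ and $n$ for $A$ as above. Start with $D_1=\dots=D_n=D$, and treat the patterns $\eta$ one at a time. Given $\eta$, choose $p_i\in E\cap D_i$ with $\hat p_i(A)=\eta_i$. For a suitable small $C$, every realization of $\bigcup_i(p_i|C)(x_i)$ in $N$ satisfies $R_\eta$. By saturation, we can shrink each $D_i$, keeping it in $p_i$, so that $D_1\times\dots\times D_n\subseteq R_\eta$. After all patterns have been treated, we have a nonempty box contained in every $R_\eta$. This contradiction proves the claim.

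The restriction map $S\to S_G(N)$ commutes with the action of $S$ and maps $\overline{\Gamma\hat w}$ onto $Y$. Let $q\in Y$, choose $p\in\overline{\Gamma\hat w}$ extending $q$, and let $k\ne l$ in $K$. Then $kp\ne lp$, because $k(upu)\ne l(upu)$. By Lemma 3.1 there are $A_1,\dots,A_r\in\mathcal B$ such that, for every $g\in\Gamma$, one of them separates $gkp$ from $glp$.

Apply the claim $r$ times. We get a definable $D$ meeting $Y$ such that every $A_i$ is constant on $D\cap\Gamma\hat w$, and hence on $D\cap\overline{\Gamma\hat w}$. By minimality of $Y$, choose $g$ with $D\in gkq$. Then $D\in gkp$, so $D\notin glp$, and so $D\notin glq$. Thus $kq\ne lq$. ∎

*Proof of Theorem C.* Suppose that $kq_0=uq_0$ for some $q_0\in S_G(N)$ and $k\ne u$. Replacing $q_0$ by $uq_0$, we may assume that $kq_0=uq_0=q_0$. In particular $q_0$ is almost periodic.

By Fact 6.1, there is an $M$-invariant type of the form
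$$q=\lim_{\mathcal D}q_i,\qquad q_i=\sigma_i(q_0),\quad\sigma_i\in\operatorname{Aut}(N/M),$$
for some ultrafilter $\mathcal D$. Each $q_i$ is almost periodic. By Lemmas 6.2 and 6.3, $uq$ is free, and hence so is $q$. We derive a contradiction by showing that the failure of freeness passes to this limit.

**The stabilizers stay away from the identity.** Automorphisms of $N$ act on $S$. They preserve multiplication, the action on types, and each family $X$. Since $I\sigma_i(u)$ is a left ideal contained in the minimal left ideal $\sigma_i(I)$, the two are equal. So there is $k_i\in K$ with
$$k_i\sigma_i(u)=u\sigma_i(k).$$
Applying both sides to $q_i$ gives $k_iq_i=uq_i$.

Let $A_1,\dots,A_r\in X$ be witnesses for $k$. For $p\in I$, some $\sigma_i(A_t)$ separates $p\sigma_i(u)$ from $p\sigma_i(k)=pk_i\sigma_i(u)$. So the $r$ sets $d_{\sigma_i(u)}\sigma_i(A_t)\in X$ are witnesses for $k_i$. By Proposition 3.3(b), the $\tau$-limit $l=\lim_{\mathcal D}k_i$ satisfies $\rho_X(l)\ge1/r$. Hence $l\ne u$.

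**The limit has a nontrivial stabilizer.** Choose $p_i\in I$ with $p_iq_i=q_i$. Put $p_\infty=\lim_{\mathcal D}p_i\in I$ and $a=(up_\infty)^{-1}\in K$. Then $ap_\infty=u$. We show that $aq=laq$.

Fix finitely many formulas over $N$, and let $c(q')$ be the tuple of their truth values in a type $q'$. The functions $p\mapsto c(pq_i)$ and $p\mapsto c(plq_i)$ on $I$ are given by a fixed number of members of one VC family, independent of $i$. By Lemma 2.1 there are a nonempty clopen $U\subseteq I$ and values $e,e'$ such that, for $\mathcal D$-almost all $i$,
$$c(pq_i)=e\ \text{ for all }p\in U,\qquad c(pq_i)=e'\ \text{ for all }p\in Ul.$$
The set $Ul$ is clopen, so Lemma 3.2(a) gives $Uk_i\cap Ul\ne\emptyset$ for almost all $i$. Since $pk_iq_i=pq_i$ for $p\in I$, it follows that $e=e'$.

Let $g\in\Gamma$ satisfy $gp_\infty\in U\cup Ul$. Then $gp_i\in U\cup Ul$ for almost all $i$, so
$$c(gq)=\lim_{\mathcal D}c(gp_iq_i)=e.$$
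By continuity, $c(sq)=e$ for every $s\in S$ with $sp_\infty\in U\cup Ul$.

Choose $f\in\Gamma$ with $fu\in U$. Then $fap_\infty=fu\in U$ and $flap_\infty=fl\in Ul$. Hence $c(faq)=c(flaq)$. The finite set of formulas was arbitrary, so Lemma 3.1 gives $aq=laq$. Since $l\ne u$, this contradicts the freeness of $q$. ∎
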